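# Rational points and adelic volumes on intersections of two quadrics in seven variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the Riemann hypothesis for quadratic characters and for curves of genus two, we prove the conjectures of Manin and Peyre for every smooth intersection of two quadrics in $\mathbf P^6$ over $\mathbf Q$. The exceptional set is the union of the rational planes. This follows from a Hardy–Littlewood formula with a power saving, in a range beyond the square-root barrier of the circle method.

## 1. Introduction

One expects the number of solutions of bounded height of a system of Diophantine equations to be approximated by an adelic volume. Chambert-Loir and Tschinkel [CLT] determined the asymptotic behavior of these volumes in great generality, and explained how they encode the singular series and singular integral of the circle method. The remaining problem is to compare the number of points with the volume.

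For many varieties with a dense orbit this comparison is now known; see [TTT]. Without a group action, the main tool is the circle method. Consider $R$ quadratic equations in $n$ variables of size $B$. The volume has order $B^{n-2R}$, while a typical value of the associated exponential sum has order $B^{n/2}$. Bounding this sum in absolute value on the minor arcs therefore requires $n>4R$. This is the *square-root barrier*.

We treat the case $R=2$, $n=7$, in which the main term $B^3$ is smaller than $B^{n/2}$ by a factor $B^{1/2}$.

### 1.1. The Hardy–Littlewood formula

Let $M_1,M_2$ be symmetric integral $7\times7$ matrices, and set $F_i(x)=x^{\mathsf T}M_ix$ and $F=(F_1,F_2)$. We assume that $F=0$ defines a smooth complete intersection $X\subset\mathbf P^6$. Such a variety contains finitely many planes. Let $X^\circ$ be the complement of those defined over $\mathbf Q$.

Write $e(t)=\exp(2\pi it)$. For $w\in C_c^\infty(\mathbf R^7\setminus\{0\})$, let
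$$\sigma_\infty(w)=\int_{F=0}w\,\Big|\frac{dx}{dF_1\wedge dF_2}\Big|,\qquad 
\mathfrak S=\sum_{q\ge1}q^{-7}\sum_{a\bmod q}^{*}\ \sum_{x\bmod q}e\Big(\frac{a\cdot F(x)}q\Big).$$
The star restricts the sum to pairs $a$ with $\gcd(a_1,a_2,q)=1$.

**Hypothesis (GRH).** *The Dirichlet L-functions of real characters satisfy the Riemann hypothesis. The Hasse–Weil L-function of every smooth projective curve of genus two over $\mathbf Q$ is entire of order one, and satisfies the standard functional equation and the Riemann hypothesis.*

Meromorphic continuation and the functional equation are known for these curves [BCGP].

**Theorem 1.1.1.** *Assume (GRH). For every smooth $X$ as above and every $w\in C_c^\infty(\mathbf R^7\setminus\{0\})$,*
$$\sum_{x\in\mathbf Z^7,\ [x]\in X^\circ}w(x/B)=\mathfrak S\,\sigma_\infty(w)\,B^3+O(B^{3-1/60}).$$

No condition is imposed on the pencil spanned by $F_1$ and $F_2$. In particular, diagonal forms are allowed. The rational planes do have to be removed (§5.2).

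### 1.2. Points of bounded height

Fix a norm on $\mathbf R^7$. For primitive $x\in\mathbf Z^7$, the formula $H([x])=\|x\|^3$ defines an anticanonical height on $X$. Let $\tau_X$ be the corresponding Tamagawa measure on $X(\mathbb A_{\mathbf Q})$, as in [Pe] and [CLT].

**Theorem 1.2.1.** *Assume (GRH). As $T\to\infty$,*
$$\#\{x\in X^\circ(\mathbf Q):H(x)\le T\}=\tfrac13\,\tau_X(X(\mathbb A_{\mathbf Q}))\,T+o(T).$$

In particular, $X$ then satisfies the Hasse principle. Weak approximation holds as soon as $X(\mathbf Q)\neq\varnothing$, by [CSS]. Hence this is the formula predicted in [FMT] and [Pe].

Both theorems are conditional, and we do not know how to remove (GRH). The method does not reach six variables.

### 1.3. Earlier work and method

For smooth pairs of quadrics, an asymptotic formula was obtained by Birch [Bi] for $n\ge14$ and by Munshi [Mu] for $n\ge11$. Li, Rydin Myerson and Vishe [LRV] reached $n\ge10$, and $n=9$ under the Lindelöf hypothesis. Kim and Yeon [KY] recently reached $n\ge4R+1$ for all $R$, hence $n\ge9$ for pairs. Nine variables had been treated earlier by Cook [Co] for diagonal forms, and by Vishe [Vi] over function fields.

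Our starting point is the divisor switching which also underlies the two-dimensional delta symbol of [LRV]. The zeros of $F$ are the solutions of $F(x)\equiv0\pmod k$, with the solutions of $F(x)=kr$, $r\neq0$, removed. We average over $k$ of size slightly less than $B^{3/2}$.

The congruence problem is kept in the form of complete exponential sums. Poisson summation attaches a curve of genus two to each general frequency, and we obtain cancellation in $k$ from its L-function. This use of L-functions of hyperplane sections is due, for cubic forms, to Hooley [Ho1, Ho2] and Heath-Brown [HB3]. That degenerate frequencies account for linear subspaces was shown for diagonal cubics in [HB3] and [Wa].

The second problem counts points on a varying quadric of the pencil. We treat it by the delta method of [DFI] and [HB2]. Both problems have main terms much larger than $B^3$, and we cancel these by comparing each problem with the same model.

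### Roadmap of the paper

Section 2 describes the geometry of the frequencies. Section 3 estimates the local exponential sums. Section 4 compares the number of points with the volume and proves both theorems. Section 5 gives examples. The Appendix contains the two consequences of (GRH) that we use.

Implied constants may depend on $F$, $w$ and $\varepsilon$, and $\varepsilon>0$ may change from line to line. A quantity is *negligible* if it is $O(B^{-A})$ for every $A$. We write $(m,n)$ for a greatest common divisor and $\chi_p$ for the Legendre symbol. We often use that, for $n\neq0$, at most $O((Z|n|)^\varepsilon)$ integers up to $Z$ divide a power of $n$.

## 2. Pencils of quadrics and dual vectors

### 2.1. Simultaneous diagonalization

For $\lambda=(\lambda_1,\lambda_2)$ and $c\in\mathbf C^7$, set
$$M_\lambda=\lambda_1M_1+\lambda_2M_2,\qquad\Delta(\lambda)=\det M_\lambda,\qquad D_c(\lambda)=c^{\mathsf T}\operatorname{adj}(M_\lambda)\,c .$$
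These binary forms have degrees $7$ and $6$. Since $X$ is smooth, $\Delta$ has distinct roots [Re]. After changing the basis of the pencil by an element of $\mathrm{SL}_2(\mathbf Z)$, we may assume that $\det M_1\neq0$.

Let $\theta_1,\dots,\theta_7$ be the roots of $\delta(t)=\Delta(t,1)$. Let $v_i$ span the kernel of $\theta_iM_1+M_2$. We choose these vectors Galois-equivariantly, with algebraic integer coordinates. They form a basis of $\mathbf C^7$ which is orthogonal for both forms. Put
$$\ell_i(\lambda)=\lambda_1-\theta_i\lambda_2,\qquad b_i=F_1(v_i)\neq0,\qquad c_i=c\cdot v_i .$$
Then $M_\lambda v_i=\ell_i(\lambda)M_1v_i$, and
$$D_c=\det M_1\sum_ib_i^{-1}c_i^2\prod_{j\ne i}\ell_j,\qquad D_c(\theta_i,1)=\kappa_ic_i^2,\quad \kappa_i=\delta'(\theta_i)/b_i. \tag{2.1.1}$$
Thus, in suitable linear coordinates, the map $c\mapsto D_c$ squares each coordinate. In particular it is finite. The same description holds modulo all but finitely many primes.

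**Lemma 2.1.2.**

a) *The form $\Delta$ has $O(1)$ zeros in $\mathbf P^1(\mathbf Z/p^v)$, uniformly in $p$ and $v$.*

b) *For $n,R\ge1$, there are $O(n^\varepsilon(R^2/n+1))$ primitive $\lambda\in\mathbf Z^2$ with $|\lambda|\le R$ and $n\mid\Delta(\lambda)$.*

c) *For primitive $\lambda$, the kernel of $2M_\lambda$ modulo $q$ has $O((q,\Delta(\lambda)))$ elements.*

*Proof.* Part a) is Hensel's lemma. Hence the vectors in b) lie in $O(n^\varepsilon)$ lattices of index $n$. Each of these contains $O(R^2/n+1)$ primitive vectors of length at most $R$.

The $6\times6$ minors of $M_\lambda$ have no common zero on $\mathbf P^1$, so their gcd is bounded for primitive $\lambda$. Part c) follows from the Smith normal form. ∎

### 2.2. Special vectors

We call $c\ne0$ *exceptional* if $D_c$ is a square in $\mathbf C[\lambda]$, or if some root of $\Delta$ is a multiple root of $D_c$. We identify a plane on $X$ with the corresponding three-dimensional vector space $\Pi$.

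We use the dimension growth theorem [Sa]: an integral projective variety over $\mathbf Q$ of dimension $m$ and degree at least two has $O(C^{m+\varepsilon})$ rational points of height at most $C$.

**Lemma 2.2.1.** *Let $C\geq1$. In b)–d), $c$ ranges over the integral vectors with $0<|c|\le C$.*

a) *The form $D_c$ is a square in $\mathbf C[\lambda]$ if and only if $c\in\Pi^\perp$ for one of the finitely many planes $\Pi$ on $X$. If $\Pi$ is rational and $c\in\Pi^\perp\cap\mathbf Z^7$, then $-D_c$ is a square in $\mathbf Z[\lambda]$.*

b) *The number of $c$ for which $\theta_i$ is a multiple root of $D_c$ is $O(C^3)$ if $\theta_i\notin\mathbf Q$, and $O(C^{4+\varepsilon})$ if $\theta_i\in\mathbf Q$.*

c) *The number of $c$ for which $D_c$ has a multiple root is $O(C^{5+\varepsilon})$.*

d) *For $z\in\{0,1\}$, the sum of $\prod_{c_i\ne0}|c_i|^{-1/2}$ over the $c$ with exactly $z$ vanishing $c_i$ is $O(C^{(7-z)/2+\varepsilon})$.*

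*Proof.* a) By (2.1.1), $D_c$ is a square exactly when $\sqrt{\kappa_i}\,c_i=h(\theta_i)$ for all $i$, for some choice of square roots and some polynomial $h$ of degree at most $3$. Each choice of square roots defines a four-dimensional space of vectors $c$.

Recall Euler's identities $\sum_i\theta_i^j/\delta'(\theta_i)=0$ for $0\le j\le5$. They show that the annihilator of this space consists of the vectors $\sum_i\sqrt{\kappa_i}\,f(\theta_i)\delta'(\theta_i)^{-1}v_i$ with $\deg f\le2$. They also show that $F$ vanishes on this annihilator.

Conversely, the determinant of $M_\lambda$ on the hyperplane $c^\perp$ equals $D_c(\lambda)$ up to a nonzero square constant. If this hyperplane contains a common isotropic subspace of dimension three, the determinant is minus a square, over the field of definition of $c$ and of the subspace.

b) If $\theta_i$ is irrational, $D_c$ is divisible by the square of its minimal polynomial. It therefore lies in a linear space of dimension at most $3$, and $c$ lies in a variety of the same dimension. If $\theta_i$ is rational, then $c_i=0$ by (2.1.1), and the six other coordinates satisfy a nondegenerate quadratic equation.

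c) The discriminant hypersurface of binary sextics is irreducible of degree $10$. Every component of its preimage under $c\mapsto D_c$ maps onto it. The image of a hyperplane has degree dividing $2^5$, so no component is linear. Now apply dimension growth.

d) The nonzero $c_i$ are the conjugates of an integral element of a fixed étale algebra of degree $7-z$. Their product is a nonzero integer $O(C^{7-z})$. Counting ideals and units shows that each value occurs $O(C^\varepsilon)$ times. ∎

**Lemma 2.2.2.** *Let $c\in\mathbf Z^7$ with $|c|\le B$, let $1\le R\le B$, and suppose that $D_c$ is not a square in $\mathbf C[\lambda]$. Then $-D_c(\lambda)$ is a square for $O(B^\varepsilon R^{4/3})$ primitive $\lambda$ with $|\lambda|\le R$.*

*Proof.* We use the square sieve [HB1]. Let $P=B^\varepsilon R^{2/3}$. For all but $O(\log B)$ primes $p\in[P,2P]$, the form $D_c$ is not a constant times a square modulo $p$. For such $p$, homogeneity and Weil's bound give
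$$\sum_{\lambda\in\mathbf F_p^2}\chi_p(-D_c(\lambda))\,e(h\cdot\lambda/p)\ll p\,(p,h_1,h_2)^{1/2}.$$
If $-D_c(\lambda)$ is a nonzero square, the sum of $\chi_p(-D_c(\lambda))$ over these primes is $\gg P/\log P$.

Square this sum, and sum over $\lambda$ against a nonnegative majorant of the disc whose Fourier transform is supported in a ball of radius $O(1/R)$. By Poisson summation, each pair of distinct primes contributes $O(R^2/P+P^2)$. The number of nonzero squares is therefore $O(R^2P^{-1}\log P+P^2)$. The value zero occurs $O(1)$ times. ∎

## 3. Exponential sums

### 3.1. Gauss sums

For $c\in\mathbf Z^7$ and $\lambda\in\mathbf P^1(\mathbf Z/q)$, define
$$G_q(a,c)=\sum_{x\bmod q}e\Big(\frac{a\cdot F(x)+c\cdot x}{q}\Big),\qquad T_q(\lambda,c)=\sum_{t\in(\mathbf Z/q)^\times}G_q(t\lambda,c).$$
Squaring and using Lemma 2.1.2 gives, for $a$ primitive modulo $q$,
$$G_q(a,c)\ll q^{7/2}(q,\Delta(a))^{1/2}. \tag{3.1.1}$$
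The sum $T_q$ is unchanged when $c$ is multiplied by a unit. Hence it is multiplicative in $q$.

Let $\operatorname{sq}(n)$ be the largest integer whose square divides $n$. For $q=p^j$ and primitive $\lambda\in\mathbf Z_p^2$, set
$$p^v=(q,\Delta(\lambda)),\qquad\tau_q(\lambda,c)=\operatorname{sq}\big((p^{j+v},D_c(\lambda))\big).$$

**Lemma 3.1.2.** *Let $q=p^j$ with $j\geq1$.*

a) *$T_q(\lambda,c)=0$ unless $p^{j+v-1}\mid D_c(\lambda)$.*

b) *$T_q(\lambda,c)\ll q^4\tau_q(\lambda,c)$.*

c) *If $p\nmid2\Delta(\lambda)$, then $T_p(\lambda,c)=p^4\chi_p(-D_c(\lambda))$.*

d) *Unless $\lambda\bmod p$ is both a root of $\Delta$ and a multiple root of $D_c$, one has $T_q(\lambda,c)\ll q^4\operatorname{sq}((q,D_c(\lambda)))$.*

*Proof.* a) Write $M=M_\lambda$. Translating $x$ by the kernel of $M$ modulo $q$ shows that all the $G_q(t\lambda,c)$ vanish unless $c=Mz+qb$ for some $z,b\in\mathbf Z_p^7$. In that case, for $h\in p\mathbf Z_p$, translating $x$ by $-ht^{-1}z$ gives
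$$G_q(t\lambda,(1+2h)c)=e\big(-t^{-1}(h+h^2)\,z^{\mathsf T}Mz/q\big)\,G_q(t\lambda,c).$$
Sum over $t$ and average over $h$. We find that $T_q=0$ unless $p^{j-1}\mid z^{\mathsf T}Mz$. Assertion a) now follows from
$$D_c(\lambda)=\Delta(\lambda)\,(z^{\mathsf T}Mz+2q\,b\cdot z)+q^2\,b^{\mathsf T}\operatorname{adj}(M)\,b .$$

b) For any fixed $p$, this follows from a) and (3.1.1). For all but finitely many $p$, we can diagonalize the form over $\mathbf Z_p$ as $\sum u_ix_i^2$, with $u_1,\dots,u_6$ units. Let $c'_i$ be the new coordinates of $c$.

The Gauss sum vanishes unless $p^v\mid c_7'$. It then equals
$$\eta\,p^{(7j+v)/2}\chi_p(t)^{j-v}e\big(-(4t)^{-1}n/q\big),$$
where $|\eta|=1$ and $\eta$ is independent of $t$. Here $n=\sum c_i'^2/u_i$, the last term being omitted if $v=j$. In both cases,
$$\operatorname{ord}_pD_c(\lambda)\ge v+\min(j,\operatorname{ord}_pn).$$

If $j+v$ is even, the sum over $t$ is a Ramanujan sum. Its absolute value is at most $q$ when $q\mid n$, is $q/p$ when $\operatorname{ord}_pn=j-1$, and is zero otherwise. If $j+v$ is odd, the sum vanishes unless $\operatorname{ord}_pn=j-1$, and then has absolute value $q/\sqrt p$. Each case gives b). The same evaluation with $j=1$ and $v=0$ gives c).

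d) If $p\nmid\Delta(\lambda)$, this is b). Otherwise, change $\lambda$ within its class modulo $q$ so that $p^{j+1}\nmid D_c(\lambda)$, and apply b). ∎

### 3.2. Sums over the whole pencil

Set
$$a_c(q)=q^{-9/2}\sum^*_{a\bmod q}G_q(a,c)=q^{-9/2}\sum_{\lambda\in\mathbf P^1(\mathbf Z/q)}T_q(\lambda,c).$$
Let $W_{p^j}(c)$ be the mean of $\tau_{p^j}(\lambda,c)$ over $\mathbf P^1(\mathbf Z_p)$, and extend $W_q(c)$ multiplicatively. Lemmas 3.1.2 b) and 2.1.2 a) give
$$a_c(p^j)\ll p^{j/2}W_{p^j}(c),\qquad W_p(c)\ll1,\qquad W_{p^j}(c)\ll p^{j/2}. \tag{3.2.1}$$
Consequently, uniformly for all $c\in\mathbf Z^7$, including $c=0$,
$$\sum_q|a_c(q)|\,q^{-3/2-\varepsilon}\ll1. \tag{3.2.2}$$
In particular, $\mathfrak S=\sum q^{-5/2}a_0(q)$ converges absolutely.

**Proposition 3.2.3.** *Let $c\neq0$ be non-exceptional, and let $Z\ge1$.*

a) *One has $\sum_{q\le Z}|a_c(q)|\ll Z(Z|c|)^\varepsilon$.*

b) *Assume (GRH), and suppose that $D_c$ has distinct roots. For $\varphi$ smooth and supported in $[1,2]$,*
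$$\sum_qa_c(q)\varphi(q/Z)\ll\|\varphi\|_{C^2}\,Z^{1/2}(Z|c|)^\varepsilon\max_{q\le2Z}W_q(c).$$

*Proof.* Being exceptional is a Zariski closed condition, as is having a multiple root. So there is an even integer $n_c\neq0$, bounded by a power of $2|c|$, such that for $p\nmid n_c$ the reduction of $c$ is non-exceptional. In case b), we may also take $n_c$ divisible by the discriminant of $D_c$.

For $p\nmid n_c$, Lemma 3.1.2 c) and d) give
$$a_c(p)=p^{-1/2}\sum_{\lambda\in\mathbf P^1(\mathbf F_p)}\chi_p(-D_c(\lambda))+O(p^{-1/2}),$$
which is $O(1)$ by Weil's bound. For $j\ge2$, only roots of $D_c$ modulo $p$ contribute, so $a_c(p^j)\ll p^{j-1}$. For $p\mid n_c$ we have $a_c(p^j)\ll p^j$. The Euler product at $1+\varepsilon$ now gives a).

In case b), for $p\nmid n_c$, the set where $p^i\mid D_c(\lambda)$ has measure $O(p^{-i})$. Lemma 3.1.2 a) and d) then give $a_c(p^j)\ll p^{j/2-\lfloor j/2\rfloor}\le p^{j/2-1}$ for $j\ge2$.

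Write $q=q_1q_2$, where $q_1$ is prime to $n_c$ and $q_2$ divides a power of $n_c$. Apply Lemma A.1 to the sum over $q_1$, and use $a_c(q_2)\ll q_2^{1/2+\varepsilon}W_{q_2}(c)$. ∎

### 3.3. The bad factors on average

In our application, $c$ has size only about $Z^{1/3}$. The following estimate is designed for this short range.

**Proposition 3.3.1.** *For $C,Z\ge1$,*
$$\sum_{0<|c|\le C}\ \max_{q\le Z}W_q(c)\ll(CZ)^\varepsilon\,(C^7+Z^{13/6}).$$

*Proof.* We first show that primitive vectors contribute $O(Z^\varepsilon(C^7+Z^2))$. The idea is that a large value of $W_q(c)$ forces a triple root of $D_c$ to a modulus much smaller than $q$.

*Step 1: a congruence condition.* Fix a primitive $c$ and a $q\le Z$ attaining the maximum. Let $p^j\,\|\,q$. For some $h$ with $0\le h\le j$, we have $W_{p^j}(c)\le(j+1)p^h\operatorname{vol}(\Omega)$, where
$$\Omega=\{\lambda:\operatorname{ord}_pD_c(\lambda)\ge2h,\ \operatorname{ord}_p\Delta(\lambda)\ge2h-j\}.$$
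In each of the charts $(t,1)$ and $(1,t)$, with $t\in\mathbf Z_p$, this set is a union of at most $42$ discs. Let $t_0+p^f\mathbf Z_p$ be a largest one. Then $W_{p^j}(c)\ll(j+1)p^{h-f}$.

Let $D^{[i]}$ be the Taylor coefficients of $D_c$ at $t_0$. After decreasing $h$ by a bounded amount, which is zero for almost all $p$, we have
$$\operatorname{ord}_pD^{[i]}\ge2h-if,\qquad h\le3f,\qquad2h\le j+f.$$
The first inequality holds because an integer-valued polynomial of degree at most $6$ has coefficients in $\frac1{720}\mathbf Z_p$. The second follows from it, since the content of $D_c$ is bounded. The third follows from Hensel's lemma for $\Delta$.

Put $u=h-f$, and retain only the primes with $u\ge1$. For these, $u\le2f$ and $2u+f\le j$. Define
$$\mu_0=\mu_1=\mu_2=\mu=\min(u,f),\qquad\mu_3=\min(\mu,\max(0,2u-f)),\qquad\mu_4=u-\mu .$$
Then $\mu\ge1$ and $\mu\ge\mu_3\ge\mu_4\ge0$. Moreover,
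$$p^{\mu_i}\mid D^{[i]}\quad(0\le i\le4),\qquad3\mu\le j,\qquad4\mu\le j+\mu_3. \tag{3.3.2}$$
Let $m,m_3,m_4$ be the products of $p^\mu,p^{\mu_3},p^{\mu_4}$ over the retained primes. We obtain
$$W_q(c)\ll Z^\varepsilon mm_4,\qquad m^3\le Z,\qquad m^4\le Zm_3 .$$

*Step 2: the density of this condition.* Fix $p$, the $\mu_i$, the chart and $t_0$. We claim that the primitive $c\in\mathbf Z_p^7$ satisfying the congruences in (3.3.2) have measure
$$O(p^{-1-2\mu-\mu_3-\mu_4}).$$

Suppose first that $p$ is large. Let $k\in\{3,4,5\}$ be the number of nonzero $\mu_i$. Since $c\mapsto D_c$ is finite, $D_c$ has a root of multiplicity at least $k$ at $t_0$ for $O(p^{7-k})$ vectors $c\in\mathbf F_p^7$.

At such a vector $c\neq0$, the image of the differential of $c\mapsto D_c$ consists of the sextics vanishing at those $\theta_i$ for which $c_i=0$. These $\theta_i$ are roots of $D_c\ne0$, so at most $6-k$ of them differ from $t_0$. By Hermite interpolation, the differentials of $D^{[1]},\dots,D^{[k-1]}$ are independent. Hensel's lemma proves the claim.

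For the finitely many other primes, the same independence holds in characteristic zero. By compactness, there is a $\nu$ such that, whenever $p^\nu$ divides $D^{[0]},\dots,D^{[k-1]}$, a maximal minor of these differentials has bounded valuation. We discard the congruences with $\mu_i<\nu$, at the cost of a constant, and conclude in the same way.

*Step 3: summation.* Only $t_0\bmod p^\mu$ matters. Hence the vectors attached to $(m,m_3,m_4)$ lie in a set of classes modulo $m$ of density
$$O\big(m^\varepsilon/(\operatorname{rad}(m)\,mm_3m_4)\big).$$
Their contribution is
$$\ll Z^\varepsilon\frac{(C+m)^7}{\operatorname{rad}(m)\,m_3}\ll Z^\varepsilon\frac{C^7+Z^2}{\operatorname{rad}(m)} .$$
The integers $m_3$ and $m_4$ divide $m$, and $\sum_{m\le Z}1/\operatorname{rad}(m)\ll Z^\varepsilon$. This proves the bound for primitive vectors.

Finally, let $c=gc'$ with $c'$ primitive. Use $W_q(c)\le gW_q(c')$ when $g\le Z^{1/12}$, and $W_q(c)\ll Z^{1/2+\varepsilon}$ otherwise. ∎

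### 3.4. Sums along a member of the pencil

Let $r\in\mathbf Z^2\setminus\{0\}$. Throughout the rest of the paper we write
$$g=(r_1,r_2),\qquad r^\perp=(-r_2,r_1)=g\lambda,\qquad E=(\Delta(\lambda),D_c(\lambda)).$$
Consider the multiplicative function
$$t(q)=t_{r,c}(q)=q^{-4}\sum^*_{a\bmod q,\ a\cdot r\equiv0}G_q(a,c).$$
Let $g_E$ be the largest divisor of $g$ composed of primes $p$ such that $p^2\mid g$ or $p\mid E$.

**Lemma 3.4.1.**

a) *One has $t(p)\ll p$. For $q=p^j$,*
$$t(q)\ll(q,g)\,q^{1/2}\Big(\frac q{(q,g)},E\Big)^{1/2}\le q\,(q,g)^{1/2}.$$

b) *If $E\neq0$, then $\sum_{q\le Z}|t(q)|\ll Z(ZgE)^\varepsilon g_E^{1/2}$.*

c) *If $E=0$ and $\lambda$ is a simple root of $D_c$, then $\sum_{q\le Z}|t(q)|\ll Z(Zg|c|)^\varepsilon g^{1/2}$.*

d) *If $q$ is prime to $2g\Delta(\lambda)D_c(\lambda)$, then $t(q)=\mu^2(q)\big(\frac{-D_c(\lambda)}q\big)$.*

*Proof.* Let $q=p^j$ and $p^i=q/(q,g)$. Then $q^4t(q)$ is the sum of $T_q(\lambda',c)$ over the at most $2(q,g)$ points $\lambda'\in\mathbf P^1(\mathbf Z/q)$ congruent to $\lambda$ modulo $p^i$. Since $\tau_p=1$ away from the roots of $\Delta$, we get $t(p)\ll p$.

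In general, $\tau_q(\lambda',c)\le q^{1/2}p^{s/2}$, where $p^s=(q,\Delta(\lambda'),D_c(\lambda'))$. If $s\le i$, then $p^s\mid E$. If $s>i$, then $p^i\mid E$, and there are $O(q/p^s)$ such points $\lambda'$. Summation gives a).

For b), we have $t(p^j)\ll p^{\lfloor j/2\rfloor}$ if $p\nmid gE$. By a), we have $t(p^j)\ll p^j$ if $p\,\|\,g$ and $p\nmid E$. At the remaining primes use the last bound of a). The Euler product at $1+\varepsilon$ gives b).

In c), $\lambda$ is one of the finitely many rational roots of $\Delta$. It remains a simple root of $D_c$ modulo all primes not dividing some nonzero integer $O(|c|^2)$. If such a prime does not divide $g$, Lemma 3.1.2 d) gives $t(p^j)\ll p^{\lfloor j/2\rfloor}$. We conclude as before.

Part d) follows from Lemma 3.1.2 a) and c). ∎

## 4. Comparison of the number of points with the volume

### 4.1. The basic identity

Both sides of Theorem 1.1.1 depend only on the restriction of $w$ to the cone $F=0$. We use this freedom to remove some troublesome frequencies. Fourier transforms are normalized by $\widehat w(\xi)=\int w(x)e(-\xi\cdot x)\,dx$.

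**Lemma 4.1.1.** *We may assume that $dF$ has rank two on the support of $w$, and that $\int_{\mathbf R}w(x+tv_i)\,dt=0$ for all $x$ whenever $\theta_i\in\mathbf Q$.*

*Proof.* Let $x_0\ne0$ lie on the real cone. Choose real numbers $s_i$, indexed by the rational roots, such that $F\neq0$ and $dF$ has rank two at $x_0+\sum_{i\in S}s_iv_i$ for every nonempty set $S$ of indices. These are nonempty Zariski open conditions, since $F_1(v_i)\neq0$ and $X$ is smooth.

If $w$ is supported close enough to $x_0$, apply to it all the difference operators $w\mapsto w-w(\,\cdot-s_iv_i)$. The result has the required properties and agrees with $w$ on the cone. A partition of unity gives the general case. ∎

The image of $w\,dx$ under $F$ now has a density $J\in C_c^\infty(\mathbf R^2)$, and $J(0)=\sigma_\infty(w)$. For every rational root $\theta_i$,
$$\widehat w(\xi)=0\ \text{ if }\xi\cdot v_i=0,\qquad\widehat J(h)=0\ \text{ if }\ell_i(h)=0. \tag{4.1.2}$$
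The second equality holds because $h\cdot F$ is then invariant under translation by $v_i$.

Set
$$K=B^{149/100},\qquad\Lambda=B^2/K=B^{51/100}.$$
Fix a smooth function $U\ge0$, supported in $(1,2)$, with integral $1$. Let $K_0=\sum_kU(k/K)\sim K$. For any finitely supported function $\rho$ on $\mathbf Z^2$, one has
$$K_0\,\rho(0)=P-\sum_{r\ne0}N_r,\qquad P=\sum_kU\Big(\frac kK\Big)\sum_{r\in\mathbf Z^2}\rho(kr),\quad N_r=\sum_kU\Big(\frac kK\Big)\rho(kr). \tag{4.1.3}$$

We apply this to the counting function $\rho(m)=\sum_{F(x)=m}w(x/B)$, and also to the model
$$\rho^\flat(m)=B^3J(m/B^2)\sum_{q\le Q_0}q^{-7}\sum_{a\bmod q}^*G_q(a,0)\,e(-a\cdot m/q),\qquad Q_0=\Lambda^{11/10}.$$
The sums attached to the model are denoted by $P^\flat$ and $N_r^\flat$. In both cases only $|r|\ll\Lambda$ occurs, and all sums over $r$ are restricted to this range. By (3.2.2),
$$\rho^\flat(0)=\mathfrak S\sigma_\infty(w)B^3+O(B^{3+\varepsilon}/Q_0). \tag{4.1.4}$$

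### 4.2. The congruence problem

Detecting the congruence by additive characters and applying Poisson summation gives
$$P=B^7\sum_k\frac{U(k/K)}{k^2}\sum_{q\mid k}q^{-5/2}\sum_{c\in\mathbf Z^7}a_c(q)\,\widehat w(Bc/q). \tag{4.2.1}$$
Let $P^0$ be the contribution of $c=0$. For a rational plane $\Pi$ on $X$, put $N_\Pi=\sum_{x\in\Pi\cap\mathbf Z^7}w(x/B)$.

**Proposition 4.2.2.** *Under (GRH), one has $P=P^0+K_0\sum_\Pi N_\Pi+O(B^\varepsilon K^3)$.*

We first isolate the planes.

**Lemma 4.2.3.** *Let $\Pi$ be a rational plane on $X$. The nonzero vectors of $L=\Pi^\perp\cap\mathbf Z^7$ contribute $K_0N_\Pi+O(K^3)$ to (4.2.1).*

*Proof.* The contribution is $B^7\sum_kU(k/K)k^{-4}\sum_{0\ne c\in L}s_c(k)\widehat w(Bc/k)$, where
$$s_c(k)=k^{-3}\sum_{\substack{x\bmod k\\F(x)\equiv0}}e(c\cdot x/k)=\sum_{dq=k,\ d\mid c}d^2q^{-1/2}a_{c/d}(q).$$
Define $\beta_c$ by $s_c(k)=\sum_{n\mid k}\beta_c(n)$. Averaging $s_c(k)$ over $c\in L/kL$ picks out the $k^3$ points of $\Pi$ modulo $k$, so the average is $1$. Hence $c\mapsto\beta_c(n)$ is periodic modulo $n$, with mean zero on $L$ when $n>1$.

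Let $n_0=B^{2/5}$. First consider $n\le n_0$, temporarily including $c=0$. As $w$ has compact support and $n_0B/K\to0$, Poisson summation on $L$ shows that the terms with $1<n\le n_0$ vanish.

For $n=1$, apply Poisson summation to the lattice $(\Pi\cap\mathbf Z^7)+k\mathbf Z^7$. Its points outside $\Pi$ have length $\gg k$, and so do not contribute. Thus $B^7k^{-4}\sum_{c\in L}\widehat w(Bc/k)$ equals $N_\Pi$ up to a negligible error. Removing $c=0$ costs $O(B^{7+\varepsilon}K^{-3}n_0^2)=O(B^4)$, because $\beta_0(n)\ll n^{2+\varepsilon}$.

The terms with $n>n_0$ contribute
$$\ll B^7K^{-3}\sum_{c\in L,\ 0<|c|\le C}\ \sum_{n>n_0}|\beta_c(n)|/n,\qquad C=B^\varepsilon K/B.$$
Write $-D_c=h^2$. Suppose that $h$ has distinct roots and is prime to $\Delta$. Outside the primes dividing $2\operatorname{disc}(h)\operatorname{Res}(h,\Delta)$, we then have
$$p^{-1/2}a_c(p)=1+O(1/p),\qquad p^{-j/2}a_c(p^j)\ll W_{p^j}(c)\ll j+1 .$$
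At the other primes we use (3.2.1). The same applies to $c/d$ for $d\mid c$, so
$$\sum_n|\beta_c(n)|n^{-1/2-\varepsilon}\ll B^\varepsilon\sum_{d\mid c}d^{3/2}.$$
These vectors contribute $O(B^{7+\varepsilon}K^{-3}C^4n_0^{-1/2})=O(KB^{14/5+\varepsilon})$.

The other vectors lie on a cone of dimension three. For them, (3.2.2) gives $\sum_{n\le 2K}|\beta_c(n)|/n\ll B^\varepsilon\sum_{d\mid c}d$. Only $n\leq 2K$ occurs, so they contribute $O(B^{7+\varepsilon}K^{-3}C^3)=O(B^{4+\varepsilon})$. ∎

*Proof of Proposition 4.2.2.* Write $k=dq$ and $Z=K/d$. Up to a negligible error, we may assume that $0<|c|\le B^\varepsilon Z/B$. For fixed $d$ and $c$, the contribution is
$$B^7K^{-2}Z^{-5/2}\sum_qa_c(q)\varphi(q/Z),$$
where $\varphi$ is supported in $[1,2]$ and has bounded derivatives.

By (3.2.2), any set of vectors having $O(C^3)$ elements of length at most $C$, for every $C\geq1$, contributes
$$\ll B^\varepsilon\sum_dB^4K^{-2}Z^2\ll B^{4+\varepsilon}.$$
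By Lemma 2.2.1, this applies to the vectors for which an irrational root of $\Delta$ is a multiple root of $D_c$. It also applies to the vectors lying in two of the spaces $\Pi^\perp$, and hence to the integral vectors of $\Pi^\perp$ when $\Pi$ is not rational.

If a rational root of $\Delta$ is a root of $D_c$, the contribution vanishes by (4.1.2). Together with Lemma 4.2.3, this accounts for all exceptional vectors.

Now let $c$ be non-exceptional. For $Z\le K^{8/9}$, Proposition 3.2.3 a) gives a total of
$$\ll B^\varepsilon K^{-2}\sum_{d\ge K^{1/9}}(K/d)^{11/2}\ll B^\varepsilon K^3 .$$
For $Z>K^{8/9}$, we use Propositions 3.2.3 b) and 3.3.1 when $D_c$ has distinct roots. Otherwise we use Proposition 3.2.3 a) and Lemma 2.2.1 c). The total is
$$\ll B^\varepsilon K^{-2}\sum_{d\le K^{1/9}}\big(Z^5+B^7Z^{1/6}+B^2Z^{7/2}\big)\ll B^\varepsilon\big(K^3+B^7K^{-47/27}+B^2K^{3/2}\big).$$
The first term dominates, since $149/100>189/128$. ∎

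### 4.3. The delta method on the quadrics of the pencil

We recall the form of the delta symbol given in [HB2, Theorem 1 and Lemmas 5, 9]. For a fixed smooth function $\omega$ supported in $[1/2,1]$, every integer $n$ and every $Q>1$,
$$\mathbf 1_{n=0}=\frac{c_Q}Q\sum_{k\ge1,\ k\mid n}\Big(\omega\Big(\frac kQ\Big)-\omega\Big(\frac{|n|}{kQ}\Big)\Big),\qquad c_Q=1+O_A(Q^{-A}).$$
Put
$$h(x,y)=\sum_{j\ge1}(xj)^{-1}\big(\omega(xj)-\omega(|y|/xj)\big).$$
For $|y|\le1/2$, this function vanishes unless $x\le1$. In that range it satisfies
$$\partial_x^a\partial_y^bh\ll_A x^{-1-a-b}\big(x^A+\min(1,x/|y|)^A\big),\qquad\int h(x,y)f(y)\,dy=f(0)+O_A(x^A). \tag{4.3.1}$$
The second estimate is uniform for $f$ in a bounded subset of $C_c^\infty([-1/2,1/2])$.

Fix $r\ne0$, and put $Q_r=|r|\sqrt K$. A vector $m\in\mathbf Z^2$ lies in $\mathbf Zr$ if and only if $g\mid m$ and $n=r^\perp\cdot m/g^2$ is zero. We apply the identity above with $Q=Q_r/g$.

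The conditions $g\mid m$ and $k\mid n$ define the lattice $\mathbf Zr+gk\mathbf Z^2$. Its indicator function is
$$\frac1{g^2k}\sum_{q\mid gk}\ \sum^*_{a\bmod q,\ a\cdot r\equiv0}e(a\cdot m/q).$$
Exchanging the sums, we obtain
$$\mathbf 1_{m\in\mathbf Zr}=\frac{c_Q}{Q_r^2}\sum_q\ \sum^*_{a\cdot r\equiv0}e\Big(\frac{a\cdot m}q\Big)h\Big(x_q,\frac{r^\perp\cdot m}{Q_r^2}\Big),\qquad x_q=\frac{qg}{(q,g)Q_r}\ge\frac q{Q_r}.$$

Let $U_0$ be smooth and supported in $(-1/2,1/2)$, with $U_0(0)=1$. Multiply the last formula by $U_0(r^\perp\cdot m/Q_r^2)\,U(r\cdot m/Q_r^2)\,\rho(m)$ and sum over $m$. Poisson summation gives
$$N_r=c_QB^7Q_r^{-2}\sum_{q\le Q_r}q^{-3}\sum_{c\in\mathbf Z^7}t_{r,c}(q)\,I_q(c). \tag{4.3.2}$$
Here
$$I_q(c)=\iint\Phi(x_q,u)\,\widehat U(u')\,I(\gamma,Bc/q)\,du\,du',\qquad\gamma=\frac{\Lambda\,(ur^\perp+u'r)}{|r|^2},$$
$$I(\gamma,\xi)=\int w(x)\,e(\gamma\cdot F(x)-\xi\cdot x)\,dx,$$
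and $\Phi(x,\cdot)$ is the Fourier transform of $h(x,\cdot)U_0$. By (4.3.1), both $\Phi$ and $x\partial_x\Phi$ are $O_A((1+x|u|)^{-A})$.

Put $Y=\Lambda\sqrt K=B\sqrt\Lambda$, so that $q\le Q_r\ll Y$. The integrals over $u$ and $u'$ are concentrated where $|\gamma|\le B^\varepsilon Y/q$. Integration by parts in $x$ then allows us to truncate (4.3.2), with negligible error, to
$$|c|\le B^\varepsilon\sqrt\Lambda. \tag{4.3.3}$$

**Lemma 4.3.4.** *Let $c\neq0$ satisfy (4.3.3).*

a) *One has $I_q(c)\ll B^\varepsilon x_q^{-1}\big(q/(B|c|)\big)^3$.*

b) *If no $c_i$ vanishes, set $\nu(c)=\prod|c_i|^{-1/2}$ and $\ell=1$. If only $c_j$ vanishes, set $\nu(c)=\Lambda^{1/4}\prod_{i\ne j}|c_i|^{-1/2}$ and $\ell=|\ell_j(\lambda)|$, and assume that $\ell\neq0$. Then*
$$I_q(c)\ll B^\varepsilon\,\frac{Q_r}q\Big(\frac qB\Big)^{7/2}\nu(c)\,\ell^{-1/2}.$$
*With $(q,g)$ held fixed, $q\partial_qI_q(c)$ satisfies the same bound multiplied by $Y/q$.*

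*Proof.* The singular values of $M_\gamma$ are comparable to the $|\ell_i(\gamma)|$. Squaring the integral therefore gives
$$|I(\gamma,\xi)|^2\ll\int_{|y|\ll1}(1+|M_\gamma y|)^{-8}\,dy\ll\prod_i(1+|\ell_i(\gamma)|)^{-1}.$$
The derivative of the phase along the complex vector $v_i$ is $2\ell_i(\gamma)x^{\mathsf T}M_1v_i-\xi\cdot v_i$. Hence $I(\gamma,\xi)$ is negligible unless $|\xi\cdot v_i|\le B^\varepsilon(1+|\ell_i(\gamma)|)$ for all $i$.

At least six of the $|\ell_i(\gamma)|$ are $\gg|\gamma|$. Also $\|\Phi(x,\cdot)\|_1\ll1/x$. This proves a) and the first case of b).

In the second case, we keep the factor $|\ell_j(\gamma)|^{-1/2}$. The coefficient of $u$ in $\ell_j(\gamma)$ has absolute value $\Lambda\ell/(|r||\lambda|)\gg\ell/|r|$. Therefore
$$\int|\Phi(x_q,u)|\,|\ell_j(\gamma)|^{-1/2}\,du\ll\Big(\frac{|r|}{x_q\ell}\Big)^{1/2}\le\frac{Q_r}q\Big(\frac qB\Big)^{1/2}\Lambda^{1/4}\ell^{-1/2}.$$

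Finally, applying $q\partial_q$ has one of two effects. Either it replaces $\Phi$ by $x\partial_x\Phi$, or it changes the smooth weight and introduces a factor $O(B|c|/q)=O(B^\varepsilon Y/q)$. ∎

### 4.4. The nonzero frequencies

Let $N_r^0$ be the contribution of $c=0$ to (4.3.2).

**Proposition 4.4.1.** *Under (GRH), one has $\sum_{r\neq0}|N_r-N_r^0|\ll KB^{3/4+\varepsilon}\Lambda^{35/8}$.*

*Proof.* Let $N_{r,c}$ be the contribution of a nonzero $c$ in the range (4.3.3). We omit factors $B^\varepsilon$ throughout. Call $c$ *general* if $D_c$ is not a square in $\mathbf C[\lambda]$ and at most one $c_i$ vanishes. Lemma 2.2.1 d) gives
$$\sum_{c\text{ general}}\nu(c)\ll\Lambda^{7/4}. \tag{4.4.2}$$

Suppose that $c$ is general and $E\ne0$. Then $\ell\ne0$, and hence $\ell\gg1$, because a single vanishing $c_j$ must correspond to a rational root. By Lemma 4.3.4 b) and a smooth dyadic partition, $N_{r,c}$ is a sum of $O(\log B)$ expressions
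$$\frac{B^{7/2}\nu(c)}{\ell^{1/2}Q_r\,Z^{1/2}}\sum_{q\asymp Z}t(q)f(q),\qquad Z\ll Q_r. \tag{4.4.3}$$
Here $f\ll1$ and, for fixed $(q,g)$, we have $qf'\ll Y/Z$.

*Case 1: $c$ is general, $\Delta(\lambda)\neq0$, and $-D_c(\lambda)$ is not a square.* Write $q=q_1q_2$, where $q_2$ is the part of $q$ supported on the primes dividing $2g\Delta(\lambda)D_c(\lambda)$. Lemma 3.4.1 a) and d), together with Lemma A.2, bound the sum in (4.4.3) by
$$\sum_{q_2\ll Z}g\,(q_2E)^{1/2}(Z/q_2)^{1/2}(Y/Z)^{1/2}\ll g(EY)^{1/2}.$$
It is also $O(gZ)$ by Lemma 3.4.1 b). Taking the geometric mean of these two bounds, we get
$$N_{r,c}\ll B^{7/2}K^{-1/2}Y^{1/4}\,\nu(c)\,|\lambda|^{-1}E^{1/4}\ell^{-1/2}.$$

Let $\Delta_1$ be $\Delta$ if no $c_i$ vanishes. Otherwise let it be the quotient of $\Delta$ by the primitive integral form proportional to $\ell_j$. Then $E\ll\ell E_1$, where $E_1=(\Delta_1(\lambda),D_c(\lambda))$. The integer $E_1$ divides $\Delta(\lambda)$. It also divides the resultant of $\Delta_1$ and $D_c$, which is nonzero by (2.1.1).

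By Lemma 2.1.2 b),
$$\sum_{|\lambda|\asymp R}\frac{E_1^{1/4}}{|\lambda|^2}\ll\sum_{\substack{n\mid\operatorname{Res}(\Delta_1,D_c)\\n\ll R^7}}n^{1/4}\Big(\frac1n+\frac1{R^2}\Big)\ll1 .$$
For each $\lambda$ there are $O(\Lambda/|\lambda|)$ values of $g$. By (4.4.2), the total for this case is
$$\ll B^{7/2}K^{-1/2}Y^{1/4}\Lambda^{11/4}=KB^{3/4}\Lambda^{35/8}.$$

*Case 2: $c$ is general and $E\neq0$, but we are not in Case 1.* For each $c$, Lemma 2.2.2 leaves $O(R^{4/3})$ vectors $\lambda$ with $|\lambda|\le R$. Lemma 3.4.1 b) and (4.4.3) give
$$N_{r,c}\ll B^{7/2}\nu(c)\,(g_E/Q_r)^{1/2}.$$
Since $g_E$ is a square-full number times a divisor of $E$, we have $\sum_{g\le G}(g_E/g)^{1/2}\ll G^{1/2}$. The total is therefore
$$\ll B^{7/2}K^{-1/4}\Lambda^{1/2}\sum_c\nu(c)\sum_\lambda|\lambda|^{-1}\ll B^{7/2}K^{-1/4}\Lambda^{1/2+7/4+1/3}=KB\Lambda^{23/6}.$$

In the remaining cases we use Lemma 4.3.4 a), which gives
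$$N_{r,c}\ll\frac{B^4}{|c|^3Q_r}\sum_{x_q\le1}\frac{(q,g)}g\,\frac{|t(q)|}q . \tag{4.4.4}$$

*Case 3: $c$ is not general, and $E\neq0$.* Such $c$ lie in finitely many linear spaces of dimension at most $5$, so $\sum_c|c|^{-3}\ll\Lambda$. The sum in (4.4.4) is $O(g^{1/2})$ by Lemma 3.4.1 b), and $\sum_rg^{1/2}/|r|\ll\Lambda$. The total is
$$\ll B^4K^{-1/2}\Lambda^2=KB\Lambda^{7/2}.$$

*Case 4: $E=0$.* Then $\lambda$ represents a rational root $\theta_j$, so $|\lambda|\ll1$. Moreover $c_j=0$.

If $\lambda$ is a simple root of $D_c$, use Lemma 3.4.1 c) and $\sum_c|c|^{-3}\ll\Lambda^{3/2}$. After summing over $g\ll\Lambda$, the total is again $O(B^4K^{-1/2}\Lambda^2)$.

If $\lambda$ is a multiple root, then $\sum_c|c|^{-3}\ll\Lambda^{1/2}$ by Lemma 2.2.1 b). Write $q=(q,g)q'$, so that $x_q\le1$ forces $q'\ll\sqrt K$. Let $g^\sharp$ be the square-full part of $g$. Lemma 3.4.1 a) gives
$$|t(q)|/q\ll\big(g^\sharp\,(q',g)\big)^{1/2}.$$
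The sum in (4.4.4) is thus $O((g^\sharp K)^{1/2})$. As $\sum_{g\ll\Lambda}(g^\sharp)^{1/2}/g\ll1$, the total is
$$\ll B^4\Lambda^{1/2}=KB^2\Lambda^{3/2}.$$

With $\Lambda=B^{51/100}$, the bound of Case 1 is the largest. ∎

### 4.5. The zero frequencies

**Proposition 4.5.1.** *One has*
$$|P^0-P^\flat|+\sum_{r\neq0}|N_r^0-N_r^\flat|\ll KB^{3+\varepsilon}\Lambda^{-1/10}.$$

*Proof.* In $P^0$, the moduli $q>Q_0$ contribute
$$\ll B^7K^{-1}\sum_{q>Q_0}q^{-7/2}|a_0(q)|\ll KB^{3+\varepsilon}\Lambda^2Q_0^{-2}=KB^{3+\varepsilon}\Lambda^{-1/5},$$
by (3.2.2). On the other hand, Poisson summation in $r$ gives
$$\sum_{r\in\mathbf Z^2}\rho^\flat(kr)=\frac{B^7}{k^2}\sum_{q\le Q_0}q^{-7}\sum^*_{a\bmod q}G_q(a,0)\sum_{h\equiv ka\ (q)}\widehat J\Big(\frac{B^2h}{kq}\Big).$$
The value $h=0$ occurs exactly when $q\mid k$. Since $\widehat J(0)=\widehat w(0)$, these terms reproduce the part $q\le Q_0$ of $P^0$.

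For the other terms we may assume that $0<|h|\le L_q=B^\varepsilon q/\Lambda$. By (4.1.2), we may also assume that $\Delta(h)\neq0$. The vector $h$ is divisible by $(k,q)$, and each $h$ arises from at most $(k,q)^2$ classes $a$. So there are $O(L_q^2)$ pairs $(a,h)$.

Moreover $(q,\Delta(a))$ divides $\Delta(h)$, so (3.1.1) gives $G_q(a,0)\ll(qL_q)^{7/2}$. These terms contribute to $P^\flat$ at most
$$\ll KB^3\Lambda^2\sum_{q\le Q_0}q^{-7/2}L_q^{11/2}\ll KB^{3+\varepsilon}\Lambda^{-7/2}Q_0^3=KB^{3+\varepsilon}\Lambda^{-1/5}.$$

Now fix $r\neq0$. The change of variables $m=K(zr+yr^\perp)$ gives
$$B^7Q_r^{-2}I_q(0)=KB^3\iint J\Big(\frac{zr+yr^\perp}\Lambda\Big)h(x_q,y)U_0(y)U(z)\,dy\,dz .$$
This is always $O(KB^3)$. For $q\le Q_0$ we have $x_q\le Q_0/\sqrt K\le B^{-1/6}$. By (4.3.1), the expression then differs negligibly from
$$\sigma_r=KB^3\int J(zr/\Lambda)U(z)\,dz.$$

Poisson summation in $k$ shows that, up to a negligible error,
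$$N_r^\flat=\sigma_r\sum_{q\le Q_0}q^{-3}t_{r,0}(q).$$
Indeed, only the $a$ with $q\mid a\cdot r$ survive, because $K/Q_0$ is a positive power of $B$. It remains to estimate
$$KB^3\sum_r\sum_{q>Q_0}q^{-3}|t_{r,0}(q)|.$$

If $\Delta(\lambda)\ne0$, the inner sum is $O(B^\varepsilon g^{1/2}Q_0^{-2})$ by Lemma 3.4.1 b). Summing over $r$ gives $O(B^\varepsilon\Lambda^{-1/5})$.

For the $O(\Lambda)$ other vectors $r$, Lemma 3.4.1 a) bounds the inner sum by
$$\sum_{q>Q_0}q^{-2+\varepsilon}(q,g)^{1/2}\ll B^\varepsilon/Q_0.$$
These contribute $O(B^\varepsilon\Lambda^{-1/10})$. ∎

### 4.6. Proofs of the theorems

*Proof of Theorem 1.1.1.* Subtract the two instances of (4.1.3). Apply Propositions 4.2.2, 4.4.1 and 4.5.1, together with (4.1.4). We obtain
$$\rho(0)-\sum_\Pi N_\Pi=\mathfrak S\sigma_\infty(w)B^3+O\Big(B^\varepsilon\big(K^2+B^{3/4}\Lambda^{35/8}+B^3\Lambda^{-1/10}\big)\Big).$$
The three exponents of $B$ are $2.98$, $2.98125$ and $2.949$. All are smaller than $3-1/60$.

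Two distinct planes share $O(B^2)$ integral vectors of length $O(B)$. The left-hand side therefore differs from the weighted count on $X^\circ$ by $O(B^2)$. ∎

*Proof of Theorem 1.2.1.* Let $\sigma_\infty$ be the singular integral of the unit ball. Approximate the indicator function of $\{\eta\le\|x\|\le1\}$ from above and below by smooth weights. By a dyadic sum of Theorem 1.1.1, the vectors with $\|x\|\le\eta B$ and $[x]\in X^\circ$ number $O((\eta B)^3)$. Letting $\eta\to0$, we find
$$\#\{x\in\mathbf Z^7:\ [x]\in X^\circ,\ \|x\|\le B\}=(\mathfrak S\sigma_\infty+o(1))B^3.$$
By Möbius inversion, the number of points of height at most $T=B^3$ is $\big(\mathfrak S\sigma_\infty/2\zeta(3)+o(1)\big)T$.

Write $\mathfrak S=\prod_p\sigma_p$, where $\sigma_p$ is the measure of the cone in $\mathbf Z_p^7$. Let $\tau_v$ be the local Tamagawa volume of $X(\mathbf Q_v)$. The form $dx/(dF_1\wedge dF_2)$ is homogeneous of degree three. Integrating along the lines of the cone gives
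$$\sigma_\infty=\tfrac23\tau_\infty,\qquad\sigma_p=\frac{1-p^{-1}}{1-p^{-3}}\,\tau_p .$$
The geometric Picard group of $X$ is $\mathbf Z$, so
$$\tau_X(X(\mathbb A_{\mathbf Q}))=\tau_\infty\prod_p(1-p^{-1})\tau_p.$$
The constant is therefore $\frac13\tau_X(X(\mathbb A_{\mathbf Q}))$. ∎

## 5. Examples

### 5.1. Diagonal forms

Consider the system
$$\sum_{i=1}^7a_ix_i^2=\sum_{i=1}^7a'_ix_i^2=0.$$
It defines a smooth variety exactly when $a_ia'_j\neq a_ja'_i$ for all $i\ne j$. Under (GRH), Theorem 1.1.1 thus lowers the nine variables of [Co] to seven. All the roots of $\Delta$ are rational here, so Lemma 4.1.1 and Case 4 of Proposition 4.4.1 are needed.

### 5.2. Quartic polynomials with seven consecutive square values

The numbers $x_0^2,\dots,x_6^2$ are the values at $0,\dots,6$ of a polynomial of degree at most four if and only if
$$\sum_{i=0}^5(-1)^i\binom5ix_i^2=\sum_{i=0}^5(-1)^i\binom5ix_{i+1}^2=0 .$$
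These equations define a smooth variety $X$. All its planes are rational. They are the $64$ planes $x_i=\pm f(i)$, with $\deg f\le2$, and they correspond to the quartics that are squares.

Each plane carries $\gg B^3$ integral vectors of length at most $B$, although it has Tamagawa measure zero. The formula of Theorem 1.1.1 would therefore be false with $X$ in place of $X^\circ$. Under (GRH), the solutions coming from quartics that are not squares have the same order of magnitude, and their number is asymptotic to the adelic volume.

## Appendix. Two consequences of the Riemann hypothesis

Under (GRH), let $L(s)$ be the L-function of a nonprincipal real character or of a curve of genus two, normalized to have critical line $\operatorname{Re}s=1/2$. Let $\mathfrak q$ be its conductor. By [IK, Theorem 5.19],
$$L(s)^{\pm1}\ll\big(\mathfrak q(1+|s|)\big)^\varepsilon\qquad(\operatorname{Re}s\ge\tfrac12+\varepsilon). \tag{A.0}$$
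Let $f$ be an integral binary sextic with distinct roots. The conductor of $y^2=f(\lambda)$ is bounded by a fixed power of $2|\operatorname{disc}f|$, because its local exponents are bounded [BK].

**Lemma A.1.** *Assume (GRH). Let $f$ be as above, and let $n\ne0$ be a multiple of $2\operatorname{disc}f$. Let $a$ be a multiplicative function such that, for $p\nmid n$ and $j\ge2$,*
$$a(p)=p^{-1/2}\sum_{\lambda\in\mathbf P^1(\mathbf F_p)}\chi_p(f(\lambda))+O(p^{-1/2}),\qquad a(p^j)\ll p^{j/2-1}.$$
*Then, for $\varphi$ smooth and supported in $[1,2]$, and for $Z\ge1/2$,*
$$\sum_{(q,n)=1}a(q)\varphi(q/Z)\ll\|\varphi\|_{C^2}\,Z^{1/2+\varepsilon}|n|^\varepsilon .$$

*Proof.* The character sum is minus the trace of Frobenius on the curve $y^2=f$. For $\operatorname{Re}s\ge1/2+\varepsilon$ and $p\nmid n$, the Euler factor of $a$ is therefore $L_p(s)^{-1}(1+O(p^{-1-\varepsilon}))$. The factors $L_p(s)$ with $p\mid n$ are uniformly bounded.

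Hence the Dirichlet series of $a$, restricted to $(q,n)=1$, is $L(s)^{-1}$ times a holomorphic function which is $O(|n|^\varepsilon)$. Apply Mellin inversion and (A.0). ∎

**Lemma A.2.** *Assume (GRH). Let $m$ be a nonsquare integer, and let $n\neq0$ be a multiple of $2m$. Let $\varphi$ be smooth and supported in $[1,4]$, with $|\varphi|\le1$ and $|\varphi'|\le H$, where $H\geq1$. Then, for $Z\ge1/4$,*
$$\sum_{(q,n)=1}\mu^2(q)\Big(\frac mq\Big)\varphi(q/Z)\ll(ZH)^{1/2+\varepsilon}|n|^\varepsilon .$$

*Proof.* For $\operatorname{Re}s\ge1/2+\varepsilon$, the Dirichlet series is a nonprincipal quadratic L-function times a holomorphic function which is $O(|n|^\varepsilon)$.

Let $\widetilde\varphi$ be the Mellin transform of $\varphi$. Split the integral below at $|t|=H$. The Cauchy–Schwarz inequality and Plancherel's formula give
$$\int|\widetilde\varphi(\tfrac12+\varepsilon+it)|\,(1+|t|)^\varepsilon\,dt\ll H^{1/2+\varepsilon}.$$
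The lemma follows from Mellin inversion and (A.0). ∎

## References

[Bi] B. J. Birch, *Forms in many variables*, Proc. Roy. Soc. London Ser. A **265** (1962).

[BCGP] G. Boxer, F. Calegari, T. Gee and V. Pilloni, *Abelian surfaces over totally real fields are potentially modular*, Publ. Math. IHÉS **134** (2021).

[BK] A. Brumer and K. Kramer, *The conductor of an abelian variety*, Compositio Math. **92** (1994).

[CLT] A. Chambert-Loir and Yu. Tschinkel, *Igusa integrals and volume asymptotics in analytic and adelic geometry*, Confluentes Math. **2** (2010).

[CSS] J.-L. Colliot-Thélène, J.-J. Sansuc and P. Swinnerton-Dyer, *Intersections of two quadrics and Châtelet surfaces, I*, J. reine angew. Math. **373** (1987).

[Co] R. J. Cook, *Simultaneous quadratic equations*, J. London Math. Soc. **4** (1971).

[DFI] W. Duke, J. Friedlander and H. Iwaniec, *Bounds for automorphic L-functions*, Invent. Math. **112** (1993).

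[FMT] J. Franke, Yu. I. Manin and Yu. Tschinkel, *Rational points of bounded height on Fano varieties*, Invent. Math. **95** (1989).

[HB1] D. R. Heath-Brown, *The square sieve and consecutive square-free numbers*, Math. Ann. **266** (1984).

[HB2] D. R. Heath-Brown, *A new form of the circle method, and its application to quadratic forms*, J. reine angew. Math. **481** (1996).

[HB3] D. R. Heath-Brown, *The circle method and diagonal cubic forms*, Phil. Trans. Roy. Soc. London Ser. A **356** (1998).

[Ho1] C. Hooley, *On Waring's problem*, Acta Math. **157** (1986).

[Ho2] C. Hooley, *On octonary cubic forms*, Proc. London Math. Soc. **109** (2014).

[IK] H. Iwaniec and E. Kowalski, *Analytic number theory*, Amer. Math. Soc. Colloq. Publ. **53**, 2004.

[KY] W. Kim and K. Yeon, *On systems of quadratic forms in many variables*, arXiv:2611.40098.

[LRV] J. Li, S. L. Rydin Myerson and P. Vishe, *A two-dimensional delta symbol method and its application to pairs of quadratic forms*, preprint, 2024.

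[Mu] R. Munshi, *Pairs of quadrics in 11 variables*, Compositio Math. **151** (2015).

[Pe] E. Peyre, *Hauteurs et mesures de Tamagawa sur les variétés de Fano*, Duke Math. J. **79** (1995).

[Re] M. Reid, *The complete intersection of two or more quadrics*, Ph.D. thesis, Cambridge, 1972.

[Sa] P. Salberger, *Counting rational points on projective varieties*, Proc. London Math. Soc. **126** (2023).

[TTT] R. Takloo-Bighash, S. Tanimoto and Yu. Tschinkel, *Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces*, arXiv:2612.37749.

[Vi] P. Vishe, *Rational points on complete intersections over $\mathbf F_q(t)$*, Proc. London Math. Soc. **126** (2023).

[Wa] V. Y. Wang, *Special cubic zeros and the dual variety*, J. London Math. Soc. **110** (2024).
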